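\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\T{{\mathbb T}}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Val}{\mathrm{Val}}
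\newcommand{\wt}{\mathrm{wt}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Yau--Tian--Donaldson theorem for K\"ahler foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homologically orientable K\"ahler foliation with positive basic first Chern class on a compact manifold carries a transverse K\"ahler--Einstein metric if and only if it is {\em K-polystable}. In this case the normalized {\em transverse K\"ahler--Ricci flow} converges exponentially from every initial metric in the anticanonical class. No assumption is made on the dimension of the leaves or on their closures.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with transverse K\"ahler--Einstein metrics on compact foliated manifolds, and with the flow designed to find them. The leaves of a K\"ahler foliation are usually not closed, so its leaf space is far from being a variety. Nevertheless El Kacimi \cite{EKA} extended the Calabi--Yau theorem to homologically orientable K\"ahler foliations. The transverse Ricci flow goes back to \cite{LMR}. In \cite{BHV} Bedulli, He and Vezzoni proved a general existence theorem for transversally parabolic flows. They used it to show that the transverse K\"ahler--Ricci flow converges to an Einstein metric when the basic first Chern class $c_1^B$ is zero or negative. We settle the remaining case $c_1^B>0$.

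In this case there are obstructions, already for the foliation by points. By Chen--Donaldson--Sun \cite{CDS}, Tian \cite{Tian} and Berman \cite{Berman}, a Fano manifold is K\"ahler--Einstein exactly when it is K-polystable. The flow then converges by the work of Perelman and Tian--Zhu \cite{TZ}. A variational approach was developed in \cite{BBJ,Li,LXZ}, and one by quantization in \cite{Zhang}. For Reeb foliations of Sasaki manifolds with $c_1^B$ proportional to $[d\eta]$, the corresponding results are due to Collins--Sz\'ekelyhidi \cite{CS} and, for the flow of \cite{SWZ}, to Collins--Jacob \cite{CJ}. The toric case reduces to a real Monge--Amp\`ere equation solved in \cite{BB}. For general foliations, to our knowledge, neither an existence criterion nor the convergence of the flow was known.

Our setting is the following. Let $M$ be a compact connected manifold with a K\"ahler foliation $\F$ of complex codimension $n\geq1$. We call $\F$ {\em transversally Fano} if it is homologically orientable, that is $H^{2n}_B(M)\neq0$, and $2\pi c_1^B$ contains a transverse K\"ahler form $\omega_0$. The normalized transverse K\"ahler--Ricci flow is
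\begin{equation}\label{KRF}
\partial_t\omega_t=-\mathrm{Ric}(\omega_t)+\omega_t\,,\qquad \omega_{|t=0}=\omega_0\,.
\end{equation}
We attach to $\F$ an affine variety $Z$ with a torus action, and a subspace $\fh$, in general irrational, of the Lie algebra of the torus. The leaf space of the lift $\tilde\F$ of $\F$ to the universal cover is the quotient of an open subset of $Z$ by $\fh_\C$. Every equivariant degeneration of $Z$ with integral central fibre has a Futaki invariant depending on $\fh$. We call $\F$ {\em K-polystable} if this invariant is always nonnegative and vanishes only for the products given by the torus (see definition \ref{defK}).

\begin{theorem}\label{main}
For a transversally Fano foliation $\F$ the following are equivalent.
\begin{enumerate}
\item $\F$ has a transverse K\"ahler form with $\mathrm{Ric}(\omega)=\omega$.
\item For every transverse K\"ahler form $\omega_0\in2\pi c_1^B$, the solution of \eqref{KRF} converges exponentially fast in $C^\infty$ to a transverse K\"ahler--Einstein form.
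\item $\F$ is K-polystable.
\item $\F$ is uniformly K-polystable.
\end{enumerate}
\end{theorem}

The proof starts from a theorem of Haefliger and Salem \cite{HS}. As in \cite{HS,CT}, replacing $\fh$ by a nearby rational subspace turns the leaf space into an orbifold, which here is Fano. The Yau--Tian--Donaldson theorem for these orbifolds does not give theorem \ref{main}. Their Futaki characters are in general nonzero even when $\F$ is Einstein, and their isotropy groups are unbounded. Moreover the transverse complex structure changes with the subspace, so a K\"ahler potential for one quotient need not be a K\"ahler potential for another.

We overcome this in two steps. Proposition \ref{transfer} uses K\"ahler reduction to carry {\em all} the potentials of one quotient to a nearby one, with a small relative error in the energy. Proposition \ref{bounded} shows that optimal destabilizations of the orbifolds, with a small boundary added, give a bounded family of degenerations of one fixed variety. These results are combined with the properness principle of Darvas--Rubinstein \cite{DR}, the quantization method of Zhang \cite{Zhang} and the finite generation theorem of Liu--Xu--Zhuang \cite{LXZ}.

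Sections \ref{prelim} and \ref{stability} construct $Z$ and define stability. Section \ref{nearby} compares nearby quotients. In section \ref{flow} we study \eqref{KRF} and show that the existence of an Einstein metric is equivalent to a coercivity property. Section \ref{quant} identifies this property with uniform stability, and section \ref{final} concludes the proof.

\section{Preliminaries on transversally Fano foliations}\label{prelim}
Let $T$ be a compact torus whose complexification $\T$ acts holomorphically on a complex orbifold. We denote by $e^\xi$, $\xi\in\ft$, the elements of the noncompact factor of $\T$. They are normalized so that $|f(e^\xi y)|^2=e^{\langle p,\xi\rangle}|f(y)|^2$ for a holomorphic eigenfunction $f$ of weight $p\in\ft^*$. For a $T$-invariant function $\Phi$, the {\em moment map} $m_\Phi(y)\in\ft^*$ is the differential at $0$ of $\xi\mapsto\Phi(e^\xi y)$. If $\Phi$ is plurisubharmonic, this function of $\xi$ is convex.

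\begin{definition}\label{model}
A {\em cone model} of $\F$ consists of a connected effective complex orbifold $Y$ of dimension $n+r$, a holomorphic action of $\T$ on $Y$ and an $r$-dimensional subspace $\fh\subset\ft$ such that:
\begin{enumerate}
\item[i.] $\fh_\C$ acts locally freely, and the holomorphic holonomy pseudogroup of its orbits is equivalent to that of $\tilde\F$;
\item[ii.] there is a proper $T$-invariant smooth map $\rho\colon Y\to\fh$ with $\rho(e^\xi y)=\rho(y)+\xi$ for $\xi\in\fh$;
\item[iii.] $H^1(Y,\R)=0$, and $c_1(Y)=0$ in $H^2(Y,\R)$;
\item[iv.] $T$ is a maximal compact torus of automorphisms of $Y$.
\end{enumerate}
\end{definition}

\begin{prop}
Every transversally Fano foliation has a cone model.
\end{prop}
\begin{proof}
By \cite{EKA} there is a transverse K\"ahler metric with positive Ricci curvature. By Hebda's theorem \cite{Hebda} the space of leaf closures of $\tilde\F$ is compact. As $\tilde M$ is simply connected, $\tilde\F$ is a Killing foliation \cite{Molino}. On a generic leaf closure its pseudogroup is thus generated by a group $\Lambda$ of translations.

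We check that $\Lambda$ is finitely generated. The leaf closures in the oriented transverse frame bundle $\tilde M^\sharp$ are the fibres of an $\mathrm{SO}(2n)$-equivariant fibration over a compact manifold $B$, and $\Lambda$ is a quotient of the fundamental group of a fibre. The groups $\pi_1(\tilde M^\sharp)$ and $\pi_1(B)$ are generated by a loop coming from $\mathrm{SO}(2n)$. So $\pi_1(B)$ acts trivially on the homotopy groups of $B$, and $\pi_2(B)$ is finitely generated. The homotopy sequence gives the claim.

Under these conditions \cite[Theorem 3.4]{HS} (see also \cite[Theorem 5.7]{AC}) states the following. The pseudogroup of $\tilde\F$ is equivalent to that of a locally free action, on an orbifold $O$, of a dense contractible subgroup $\exp\fh$ of a torus $T_0$ acting effectively. Here $O$ is compact because $O/T_0$ is. Since $\exp\fh$ is contractible, a covering of $O$ is a covering of the pseudogroup, hence trivial. So $H^1(O,\R)=0$.

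Choose an invariant $\fh$-valued connection form $\theta$ on $O$. Basic Hodge theory \cite{EKA} and Bochner's formula give $H_B^{0,2}=0$. After adding a basic form to $\theta$ we may therefore assume that $d\theta$ has type $(1,1)$. Let $Y=O\times\fh$, with second projection $\rho$. The transverse $(1,0)$-forms and the components of $d\rho+2i\theta$ define an integrable complex structure on $Y$ satisfying i and ii.

If $c_1(Y)\neq0$, replace $Y$ by the complement of the zero section in $K_Y$, $T_0$ by $T_0\times S^1$ and $\fh$ by $\fh\oplus\R$. The Gysin sequence gives iii. Finally, enlarge $T_0$ to a maximal torus $T$ and average $\rho$. The action complexifies because it commutes with the cocompact action of $e^\fh$.
\end{proof}

From now on we fix a cone model and a complement $\fa$ of $\fh$ in $\ft$. We put $O=\rho^{-1}(0)$ and $T_0=\overline{\exp\fh}$. The basic forms of $\tilde\F$ are those of the $\fh$-orbits in $O$, and the basic functions are the $T_0$-invariant functions on $O$. The pull-back to the oriented frame bundle of $O$ is a homologically orientable K\"ahler foliation on a compact {\em manifold}, with the same basic forms. Hence the results of \cite{EKA,BHV} apply on $O$.

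\medskip
We now deform $\fh$. Averaging logarithms over $T$, we find a $T$-invariant transverse volume form with positive Ricci form. It is the contraction with $\fh$ of a smooth measure $\mu$ on $O$, which we normalize to have mass one.

The letters $\fk,\fk'$ will denote $r$-dimensional subspaces of $\ft_0$ close to $\fh$. On each orbit of $e^\fk$ the differential of $\rho$ is uniformly close to a fixed isomorphism, so $(y,\xi)\mapsto e^\xi y$ identifies $O\times\fk$ with $Y$. Let $\omega_\fk$ be the Ricci form of the volume form $\mu\otimes d\xi$ on $Y$, where $d\xi$ comes from a fixed scalar product on $\ft$. It is basic for the $\fk_\C$-orbits, and transversally positive by continuity in $\fk$.

If $\fk$ is {\em rational}, then $X_\fk=Y/\exp\fk_\C$ is therefore a Fano orbifold. We also regard it as a log Fano pair $(X_\fk,\Delta_\fk)$. The map $Y\to X_\fk$ is a principal torus orbibundle, and functions of weight $q\in\fk^*$ are sections of a line orbibundle $L_q$. Since $c_1(Y)=0$ and $H^1(X_\fk,\mathcal O)=0$, a multiple of the canonical bundle of $X_\fk$ is one of the $L_q$. Thus a power of $K_Y$ has a nowhere vanishing $\fk$-eigensection. We write it as a power of a multivalued volume form $\Omega$.

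Let $G$ be the group of automorphisms of $Y$ commuting with $T_0$. Each $g\in G$ multiplies $\Omega$ by a $\fk_\C$-invariant holomorphic function, hence by a constant $c_g$. In particular $\Omega$ has a rational weight $\chi\in\ft^*$. For every $\fk$, define $\psi_\fk$ by $e^{-\psi_\fk}|\Omega|^2=\mu\otimes d\xi$. Then
$$
\ddb\psi_\fk=\omega_\fk\,,\qquad \psi_\fk(e^\xi y)=\psi_\fk(y)+\langle\chi,\xi\rangle\quad(\xi\in\fk)\,.
$$

\medskip
Let $\cH_\fk$ be the set of $T_0$-invariant smooth functions $\vp$ on $O$ whose $e^\fk$-invariant extension makes $\omega_\vp=\omega_\fk+\ddb\vp$ transversally positive. Let $\cH_\fk^T$ be the subset of $T$-invariant ones. We write $\Phi=\psi_\fk+\vp$. Let $\MA_\fk(\vp)$ be the probability measure on $O$ whose contraction with $\fk$ is proportional to $\omega_\vp^n$. By Stokes' formula $\MA_\fk$ is the differential of an increasing concave functional $\cE_\fk$ with $\cE_\fk(0)=0$. We drop the index when $\fk=\fh$, and we set
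$$
\cL(\vp)=-\log\int_Oe^{-\vp}d\mu\,,\qquad \cD=\cL-\cE\,,\qquad \cJ(\vp)=\sup\vp-\cE(\vp)\geq0\,.
$$
The form $\omega_\vp$ is K\"ahler--Einstein exactly when $\MA(\vp)=\mu_\vp:=e^{\cL(\vp)-\vp}\mu$. We then call $\vp$ an {\em Einstein potential}.

The group $G$ acts on $\cH_\fk$ by $g^*\vp=\Phi\circ g-\log|c_g|^2-\psi_\fk$. This action preserves $\cL$ and changes $\cE_\fk$ by a character. So $\cD$ is invariant under a subgroup of $G$ as soon as it is bounded below on one of its orbits. For $\xi\in\ft$ we write $\vp_\xi=(e^\xi)^*\vp=\Phi\circ e^\xi-\langle\chi,\xi\rangle-\psi_\fk$. Then
\begin{equation}\label{bary}
\cE_\fk(\vp_\xi)=\cE_\fk(\vp)+\langle b_\fk-\chi,\xi\rangle\,,\qquad b_\fk=\int_Om_{\psi_\fk}\MA_\fk(0)\,,
\end{equation}
and $b_\fk$ is continuous in $\fk$. For $\vp\in\cH^T_\fk$ we put $\cN_\vp(\xi)=\int_O\vp_\xi\,d\mu$. This is a convex function on $\ft/\fk$.

\begin{lemma}\label{growth}
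For each $\fk$ we have $\cN_0\geq0$, and $\cN_0(\xi)\geq c|\xi|-C$ on $\fa$ for some $c,C>0$. Every $\cN_\vp$ has a minimum.
\end{lemma}
\begin{proof}
Jensen's inequality gives $\cN_0(\xi)\geq\cL(0_\xi)=0=\cN_0(0)$. The Hessian at $0$ is a positive multiple of $\int|\xi|^2_{\omega_\fk}d\mu$. If this vanishes, the field $\xi$ is a combination of the fields in $\fk_\C$ with invariant holomorphic, hence constant, coefficients. As $\xi$ preserves $\rho$, it lies in $\fk$. Convexity now gives the linear growth. Finally, $\cN_\vp-\cN_0$ is bounded.
\end{proof}

By the usual local theory, the functions $\vp\in\cH$ with $\sup\vp=0$ form a precompact set in $L^1$, and they satisfy $\int e^{-\alpha\vp}d\mu\leq C$ for some $\alpha\in(0,1)$.

\begin{lemma}\label{MT}
If $p\geq1$, $\vp\in\cH$ and $\sup\vp=0$, then $\log\int e^{-p\vp}d\mu\leq C_p(1+\cJ(\vp))$.
\end{lemma}
\begin{proof}
We use an auxiliary equation, in the spirit of \cite{GPT}. Let $a=\int(1-\vp)\MA(\vp)\leq1+(n+1)\cJ(\vp)$. By \cite{EKA} we can solve $\MA(u)=a^{-1}(1-\vp)\MA(\vp)$ with $\sup u=0$. Put $t=p/\alpha$. At a maximum point of $u-t\vp$ we have $\omega_u\leq t\omega_\vp$, so $1-\vp\leq t^na$ there. Hence $-t\vp\leq-u+t^{n+1}a$ everywhere, and $\int e^{-p\vp}d\mu\leq Ce^{\alpha t^{n+1}a}$.
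\end{proof}

\section{K-stability of transversally Fano foliations}\label{stability}
Let $R_p$ be the space of holomorphic functions of weight $p$ on $Y$. Put $R=\bigoplus_pR_p$, and let $\cC\subset\ft^*$ be the cone generated by the weights.

\begin{lemma}\label{cone}
The algebra $R$ is finitely generated and $R_0=\C$. The cone $\cC$ contains no line, $\cC\cap\fh^\perp=0$, and $\chi$ lies in the interior of $\cC$.
\end{lemma}
\begin{proof}
For rational $\fk$ we have $R=\bigoplus_qH^0(X_\fk,L_q)$, which is finitely generated by \cite{BCHM}, and $R_0=\C$. A line in $\cC$ would give a nowhere vanishing eigenfunction $f$ of nonzero weight. Then $d\arg f$ would not be exact, against $H^1(Y,\R)=0$.

For $0\neq f\in R_p$ the function $\log|f|^2-\langle p,\rho\rangle$ is $e^\fh$-invariant and has a maximum. Differentiating there along $e^\ft$ bounds $|p|$ by a fixed multiple of the norm of $p_{|\fh}$. So $\cC\cap\fh^\perp=0$.

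Fix a rational $\fk$ and a sufficiently divisible $m$. Contraction with $\Omega$ identifies
$$
V_m(X_\fk):=\bigoplus_{p-m\chi\in\fk^\perp}R_p\ =\ H^0(X_\fk,-m(K_{X_\fk}+\Delta_\fk))\,.
$$
If $s_i$ is an eigenbasis with weights $p_i$, then $\psi_\fk-\frac1m\log\sum|s_i|^2$ is bounded. Hence $\cN_0(\xi)\leq\max_i\langle p_i/m-\chi,\xi\rangle+C$. By lemma \ref{growth}, $\cC$ contains a neighbourhood of $\chi$ in $\chi+\fk^\perp$. By ampleness, its image in $\fk^*$ contains a neighbourhood of $\chi_{|\fk}$. So $\chi$ is an interior point.
\end{proof}

Since some $L_q$ is ample, the variety underlying $Y$ is an open subset of the normal affine variety $Z=\operatorname{Spec}R$, with complement of codimension at least two. The branch divisor of $Y$ is $\Delta_Z=-\dv\Omega$.

We fix a rational linear function $\deg$ on $\ft^*$, positive on $\cC\setminus0$, with $\deg\chi=1$. We put $W=\operatorname{Proj}R$. By \cite{Seifert}, $W$ carries a natural boundary $\Delta_W$ with $-(K_W+\Delta_W)$ ample and, for divisible $m$,
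$$
V_m(W):=\bigoplus_{\deg p=m}R_p\ =\ H^0(W,-m(K_W+\Delta_W))\,.
$$

Let $\Val$ be the set of valuations $c\operatorname{ord}_E$, where $c\in\Q_{\geq0}$ and $E$ is a $\T$-invariant prime divisor over $Z$. Let $A(v)$ be the log discrepancy with respect to $(Z,\Delta_Z)$. A rational $\xi$ in the dual cone of $\cC$ defines $\wt_\xi\in\Val$, equal to $\langle p,\xi\rangle$ on $R_p\setminus0$. We call these valuations {\em toric}. We put
$$
\tau(v)=\sup\{v(f)/m\ :\ m>0,\ 0\neq f\in R_{m\chi}\}\,.
$$
Then $A(\wt_\xi)=\tau(\wt_\xi)=\langle\chi,\xi\rangle$. By equivariant resolution, the singularities of a $\T$-invariant pair can be tested on invariant divisors. We use this without further mention.

\begin{lemma}\label{val}
Let $(X,\Delta)$ be $(W,\Delta_W)$, or $(X_\fk,\Delta_\fk)$ with $\fk$ rational. For $v\in\Val$ let $v_X$ be its restriction to $\C(X)$. There is $a\geq0$ such that
\begin{equation}\label{restrict}
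v(f)=v_X(f)+ma\quad(f\in V_m(X))\,,\qquad A(v)=A_{X,\Delta}(v_X)+a\,,
\end{equation}
where $v_X(f)$ is the order of vanishing of $f$ as a section. Every invariant divisorial valuation of $X$ has a lift with $a=0$. Moreover $(W,\Delta_W)$ is a log Fano pair, and for all $v\in\Val$ and all eigenfunctions $f$
\begin{equation}\label{izumi}
v(f)\leq CA(v)\deg f\,.
\end{equation}
\end{lemma}
\begin{proof}
Choose $f\in V_m(X)$ not vanishing at the centre of $v_X$, and put $a=v(f)/m$. The first formula follows. Equivariantly and birationally $Z$ is the product of $X$ with a torus, with invariant volume form $\gamma$. We have $\Omega^m=f\cdot(\eta\wedge\gamma)^m$, where $\eta^m$ is the pluricanonical form on $X$ dual to the section $f$. The log discrepancy of an invariant valuation with respect to $\eta\wedge\gamma$ equals that of its restriction with respect to $\eta$. This is the second formula. The preimage of a divisor over $X$ is a divisor centred on $Y$, respectively on the complement of the vertex of $Z$, and it has $a=0$.

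Take $X=X_\fk$ and $v$ nontrivial. Either $v_X$ is nontrivial, or $v=\wt_\xi$ and $a=\langle\chi,\xi\rangle>0$. In both cases $A(v)>0$. Taking $X=W$, we see that $(W,\Delta_W)$ is klt. The positivity of its $\alpha$-invariant and \eqref{restrict} give \eqref{izumi}.
\end{proof}

We call the lifts with $a=0$ {\em normalized}. A basis of a filtered vector space is {\em compatible} with the filtration if each step is spanned by a part of it. For rational $\fk$ let $s_1,\dots,s_{d_m}$ be a basis of $V_m(X_\fk)$ compatible with $v$, and put
$$
S_\fk(v)=\lim_{m\to\infty}\frac1{md_m}\sum_iv(s_i)\,.
$$
In the notation of \eqref{restrict}, $S_\fk(v)-a$ is the usual invariant $S(v_X)$ of \cite{BJ}. By \eqref{izumi} and lemma \ref{cone}, we have $v\leq CmA(v)$ on $V_m(X_\fk)\setminus0$, with $C$ independent of $\fk$.

\begin{lemma}\label{S}
For every $\eps>0$ there is a neighbourhood of $\fh$ in which all rational $\fk,\fk'$ satisfy $S_{\fk}\leq(1+\eps)S_{\fk'}$ on $\Val$. In particular $S(v)=\lim_{\fk\to\fh}S_\fk(v)$ exists. Moreover $S(\wt_\xi)=\langle b,\xi\rangle$, with $b=b_\fh$ as in \eqref{bary}.
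\end{lemma}
\begin{proof}
The weight, together with a flag valuation on a model of $\C(Z)^\T$, gives a valuation $\nu$ of rank $n+r$ on eigenfunctions. Let $\Sigma\subset\R^{n+r}$ be the closed convex cone spanned by its values. It has a proper linear projection $p$ onto $\cC$. The pairs $(\nu(f),t)$ with $0\leq t\leq v(f)$ span the subgraph of a homogeneous concave function $F_v\geq0$ on $\Sigma$.

By \cite[Proposition 4.9]{LM}, these constructions commute with restriction to a rational slice through the interior. The usual count of lattice points then shows that $S_\fk(v)$ is the mean of $F_v$ on the convex body
$$
\Sigma_\fk=\{x\in\Sigma\ :\ p(x)-\chi\in\fk^\perp\}\,.
$$
For later use, note that the limit defining $S_\fk$ is unchanged if we keep only the weights in a sublattice of finite index.

Fix an interior point $x_0$ of $\Sigma$ with $p(x_0)=\chi$. It lies in all the $\Sigma_\fk$, which are uniformly bounded. Let $I$ be an isometry, close to the identity, between the directions of $\Sigma_\fk$ and $\Sigma_{\fk'}$. For $x\in\Sigma_\fk$ put
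$$
x'=x_0+(1-\eps)I(x-x_0)=(1-\eps)x+\big[\eps x_0+(1-\eps)(I-\mathrm{id})(x-x_0)\big]\,.
$$
If $\fk,\fk'$ are close enough to $\fh$, the bracket lies in $\Sigma$. Then $x'\in\Sigma_{\fk'}$ and $F_v(x')\geq(1-\eps)F_v(x)$. So $\int_{\Sigma_{\fk'}}F_v\geq(1-\eps)^{n+1}\int_{\Sigma_\fk}F_v$, and the volumes are compared in the same way. This proves the inequality, and shows that $S(v)$ is the mean of $F_v$ on $\Sigma_\fh$. Finally, $S_\fk(\wt_\xi)=\langle b_\fk,\xi\rangle$, since the normalized weights of $V_m(X_\fk)$ equidistribute for the Duistermaat--Heckman measure.
\end{proof}

We call $v\in\Val$ {\em finitely generated} if $\gr_vR$ is. Its Rees algebra then defines an equivariant degeneration of $Z$ with integral central fibre, whose {\em Futaki invariant} is $\beta(v)=A(v)-S(v)$. When $\fh$ is rational, this is the invariant of \cite{Fujita} for $X_\fh$.

\begin{definition}\label{defK}
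The foliation $\F$ is {\em K-polystable} if $\beta(v)\geq0$ for every finitely generated $v\in\Val$, with equality only if $v$ is toric. It is {\em uniformly K-polystable} if there is $\sigma\in(0,1)$ such that
\begin{equation}\label{uniform}
A(v)\geq(1-\sigma)S(v)+\sigma\tau(v)\qquad\text{for all }v\in\Val\,.
\end{equation}
\end{definition}

We prove theorem \ref{main} for an arbitrary cone model. It follows that these notions do not depend on the model.

\begin{lemma}\label{easy}
Each of the two conditions implies $b=\chi$. If $b=\chi$, then $\tau(v)\geq S(v)$, with equality exactly when $v$ is toric. Hence uniform K-polystability implies K-polystability.
\end{lemma}
\begin{proof}
Applied to toric valuations, each condition gives $\chi-b\in\cC\cap\fh^\perp=0$. Suppose $b=\chi$. The barycentre $x$ of $\Sigma_\fh$ lies over $\chi$, so Jensen's inequality gives $S(v)\leq F_v(x)\leq\tau(v)$. In case of equality, concavity forces $F_v=\tau(v)$ on the interior of the fibre over $\chi$.

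Assume that some $f\in R_{l\chi}$ has $v(f)<l\tau(v)$. The subspace $f^jR_{jl\chi}$ fills a proportion of $R_{2jl\chi}$ which is bounded below as $j\to\infty$, and on it $v\leq jv(f)+jl\tau(v)$. So the mean of $F_v$ on the fibre is less than $\tau(v)$, a contradiction. Thus $v$ is constant on each $R_{l\chi}\setminus0$. As $\chi$ is interior to $\cC$, every invariant rational function is a ratio of two elements of some $R_{l\chi}$. Hence $v$ is trivial on $\C(Z)^\T$, that is, toric.
\end{proof}

\section{K\"ahler potentials on nearby foliations}\label{nearby}
The maximality of $T$ plays no role in this section, nor in the construction of the functionals. So the results also hold with $T_0$ in place of $T$, and then any $\omega_\vp$, $\vp\in\cH$, can serve as reference form. The constants $c,C>0$ depend only on the model and on the reference form.

\begin{prop}\label{transfer}
For every small $\eps>0$ there is a neighbourhood of $\fh$ with the following property. If $\fk,\fk'$ lie in it and $\vp\in\cH_\fk$ satisfies $\vp\leq0$, then there is $\vp'\in\cH_{\fk'}$ such that
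\begin{enumerate}
\item[i.] $|\vp'-(1-\eps)\vp|\leq\eps$ on $O$;
\item[ii.] $|\cE_{\fk'}(\vp')-\cE_\fk(\vp)|\leq C\eps(1+|\cE_\fk(\vp)|)$;
\item[iii.] if $\vp$ is $T$-invariant, so is $\vp'$, and $\cN_{\vp'}(\xi)\geq(1-\eps)\cN_\vp(\xi)+c\eps|\xi|-C$ on $\fa$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\kappa\leq\eps^2$ bound the distances of $\fk$ and $\fk'$ from $\fh$. Moment maps are taken for $T_0$. The function $\Phi=\psi_\fk+\vp$ is convex along the orbits of $e^{\ft_0}$ and differs from $\psi_\fk$ by a bounded function. Hence
\begin{equation}\label{moment}
|m_\Phi|\leq\sup|m_{\psi_\fk}|\leq C\,,\qquad m_\Phi-\chi\in\fk^\perp\,,
\end{equation}
with $C$ independent of $\vp$. The function $\Psi=\psi_\fh+|\rho|^2$ is strictly plurisubharmonic on a fixed neighbourhood of $O$. We put
$$
U=(1-\eps)\Phi+\eps\Psi
$$
and take the K\"ahler reduction of $\ddb U$ by $\fk'$, which is a smooth form of Kiselman's minimum principle \cite{Kis}.

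For $y\in O$ consider $U(e^\xi y)-\langle\chi,\xi\rangle$ on a fixed small ball of $\fk'$. Its Hessian is at least $c\eps$, and by \eqref{moment} its gradient at $0$ is $O(\kappa)$. So it has a unique minimum point $\xi(y)=O(\kappa/\eps)$, depending smoothly on $y$. Let $\Phi'(y)$ be the minimum value, and extend it by $\Phi'(e^\xi y)=\Phi'(y)+\langle\chi,\xi\rangle$ for $\xi\in\fk'$. Put $\vp'=\Phi'-\psi_{\fk'}$ and $O'=\{e^{\xi(y)}y: y\in O\}$.

The set $O'$ is a level set of the restriction of $m_U$ to $\fk'$, and $U-\Phi'$ vanishes on it together with its differential. Hence $\ddb U$ and $\ddb\Phi'$ have the same restriction to $O'$. The $\ddb U$-orthogonal complement of $\fk'_\C$ is tangent to $O'$, so $\vp'\in\cH_{\fk'}$. On $O$ we have $\Phi'-U=O(\kappa^2/\eps)$, while $\psi_\fk$, $\psi_{\fk'}$ and $\Psi$ differ by $O(\kappa)$. This gives i.

By \eqref{moment}, the derivatives of $\Phi'-(1-\eps)\Phi-\eps\psi_\fh$ along $e^{\fk'}$ are $O(\kappa)$. So this function is $O(1+\kappa|\rho|)$ on $Y$. Since $|\rho|\leq C|\xi|$ on $e^\xi O$, we get $\cN_{\vp'}=(1-\eps)\cN_\vp+\eps\cN_0+O(1+\kappa|\xi|)$, where $\cN_0$ refers to $\fh$. Lemma \ref{growth} gives iii.

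To prove ii we compare the Monge--Amp\`ere measures on $O'$. Choose orthonormal bases $\xi_a$ of $\fk$ and $\xi'_a$ of $\fk'$ at distance $O(\kappa)$. Put $x_a=\langle m_U,\xi_a'\rangle$ and $y_a=\langle m_\Psi,\xi_a\rangle$, and let $dx$, $dy$ be the wedge products of their differentials. Let $\Theta$ be the top form on $O$ whose contraction with the $\xi_a$ is $\omega_\vp^n/n!$, pulled back by the projection $Y\to O$ along $e^\fk$. Define $\Theta'$ in the same way from $\vp'$ and $\fk'$. Contracting with the $\xi'_a$, respectively the $\xi_a$, we find along $O'$
$$
\frac{(\ddb U)^{n+r}}{(n+r)!}=c_r\,\Theta'\wedge dx\,,\qquad
\frac{(\ddb\Phi)^n}{n!}\wedge\frac{(\ddb\Psi)^r}{r!}=c_r\,\Theta\wedge dy\,,
$$
with a universal constant $c_r\neq0$. Therefore $|\Theta'\wedge dx|\geq(1-\eps)^n\eps^r|\Theta\wedge dy|$.

The form $\Theta$ annihilates the directions of $e^\fk$, and $m_\Phi$ is constant in these directions. So $m_\Phi$ does not contribute to $\Theta\wedge dx$, and $|\Theta\wedge dx|=\eps^r(1+O(\kappa))|\Theta\wedge dy|$. As $O'$ is a level set of $x$, we obtain
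\begin{equation}\label{MAcomp}
|\Theta'|\geq(1-C\eps)|\Theta|\qquad\text{as measures on }O'\,.
\end{equation}
The total masses of $\Theta$ and $\Theta'$ on $O$ do not depend on the potentials, and their ratio is $1+O(\kappa)$. The projection $O'\to O$ along $e^\fk$ has degree one, so it is onto.

Apply the construction to $s\vp$, $s\in[0,1]$. Differentiating the minimum gives $\partial_s(s\vp)'(y)=(1-\eps)\vp(e^{\xi_s(y)}y)\leq0$. Hence \eqref{MAcomp} implies $\frac d{ds}\cE_{\fk'}((s\vp)')\leq(1-C\eps)\frac d{ds}\cE_\fk(s\vp)$, and so
$$
\cE_{\fk'}(\vp')\leq(1-C\eps)\cE_\fk(\vp)+\eps\,.
$$
Finally, carry $\vp'-\eps\leq0$ back to $\fk$. By i the result is at least $\vp-3\eps$. The last inequality then gives $\cE_\fk(\vp)-3\eps\leq(1-C\eps)(\cE_{\fk'}(\vp')-\eps)+\eps$. This proves ii.
\end{proof}

The next lemma is a substitute for geodesics in $\cH$.

\begin{lemma}\label{geodesic}
Let $\vp\in\cH$, $\vp\leq0$, $s\in(0,1]$ and $\eta>0$. There is $u\in\cH$, which is $T$-invariant if $\vp$ is, such that
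$$
\max\{\vp,s\inf\vp\}-\eta\leq u\leq s\vp+\eta\,,\qquad|\cE(u)-s\cE(\vp)|\leq\eta\,,\qquad\cD(u)\leq s\cD(\vp)+\eta\,.
$$
\end{lemma}
\begin{proof}
Carry $\vp$ to a rational $\fk$ and put $w=\vp'-\eps\leq0$. The bounded weak geodesic $w_s$ from $0$ to $w$ on $X_\fk$ has the symmetries of $w$, and $\max\{w,s\inf w\}\leq w_s\leq sw$. Along it $\cE_\fk$ is affine, and $\cL$ is convex by Berndtsson's theorem for log Fano pairs \cite{BBEGZ}.

By \cite{CGZ}, $w_s$ is a decreasing limit of smooth potentials of semipositive forms. We average them over the torus and multiply them by constants slightly less than $1$. This gives elements of $\cH_\fk$ with the same properties as $w_s$, up to an arbitrarily small error. We carry one of them back to $\fh$. The errors from proposition \ref{transfer} are $O(\eps(1+\sup|\vp|))$, and $\eps$ is arbitrary.
\end{proof}

\section{The transverse K\"ahler--Ricci flow}\label{flow}
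In this section $(\cH',G')$ stands for either $(\cH,G)$ or $(\cH^T,e^\ft)$. On $O$, equation \eqref{KRF} is equivalent to
\begin{equation}\label{scalar}
\partial_t\vp=f:=\log\frac{\MA(\vp)}{\mu_\vp}\,.
\end{equation}
By \cite[Theorems 1.1 and 6.2]{BHV} it has a unique solution, defined for all $t\geq0$. The flow commutes with $G$ and preserves $\cH'$. By Jensen's inequality $\cL$ decreases and $\cE$ increases along it, strictly unless $\vp$ is an Einstein potential.

\subsection{A compactness result}

\begin{lemma}\label{smoothing}
Consider the solutions of \eqref{scalar} with $\sup\vp_0=0$ and $\cJ(\vp_0)$ less than a given constant. For $t$ in a compact subset of $(0,1]$, the functions $\vp_t$ are uniformly bounded in $C^\infty$ and the forms $\omega_{\vp_t}$ are uniformly positive. Moreover $\vp_t\geq\vp_0-o(1)$ uniformly as $t\to0$.
\end{lemma}
\begin{proof}
Let $\phi$ solve $\partial_t\phi=\log(\MA(\phi)/\mu)+\phi$ with $\phi_0=\vp_0$. Then $\vp_t=\phi_t-\int_0^t\cL(\phi_s)ds$. By lemma \ref{MT} it is enough to prove the statement for $\phi$, together with an upper bound. The maximum principle gives $\phi_t\leq Ct$.

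\medskip
\noindent$\bullet$ {\em The lower bound.} We adapt a barrier of \cite{GZ}. Fix $s\in(0,1]$, and let $u\in\cH$, with $\sup u=0$, have $\MA(u)$ proportional to $e^{-(1+1/s)\vp_0}\mu$. By lemma \ref{MT} this density is bounded in every $L^p$. Yau's Moser iteration, which uses only Stokes' formula and the Sobolev inequality of $O$, gives $u\geq-C_s$. Put
$$
w=(1-t/s)\vp_0+(t/s)u+h(t)\,,\qquad t\in[0,s]\,.
$$
From $\omega_w\geq(t/s)\omega_u$ and $\vp_0,u\leq0$ we get
$$
\log\frac{\MA(w)}\mu+w\geq n\log t-\frac{\vp_0}s-C_s+h\,,\qquad \partial_tw\leq-\frac{\vp_0}s+h'\,.
$$
So $w$ is a subsolution if $h'=h+n\log t-C_s$ and $h(0)=0$. Hence $\phi_s\geq u+h(s)$. With $s=1$ we also get $\phi_t\geq\vp_0-o(1)$.

\medskip
\noindent$\bullet$ {\em The higher estimates.} Restarting at a positive time, we may assume that $\phi$ is bounded. We then argue as in \cite{ST}, using only local computations and the maximum principle. With $\Box=\partial_t-\Delta_{\omega_\phi}$ we have
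\begin{align*}
\Box\big((1-e^{-t})\dot\phi-\phi-nt\big)&=-\mathrm{tr}_{\omega_\phi}\omega\,,\\
\Box\big(e^{-t}\dot\phi+\phi-n\log t\big)&=\dot\phi-n+\mathrm{tr}_{\omega_\phi}\omega-n/t\,.
\end{align*}
Since $\mathrm{tr}_{\omega_\phi}\omega\geq ce^{-\dot\phi/n}$, these identities bound $\dot\phi$ on both sides for $t>0$. After restarting again, the maximum principle for $t\log\mathrm{tr}_\omega\omega_\phi-C\phi$, with $C$ large, shows that $\omega_\phi$ and $\omega$ are uniformly equivalent for $t>0$. The interior estimates of \cite{ShW} give the rest.
\end{proof}

\begin{lemma}\label{compact}
Let $\vp_j\in\cH'$ have bounded $\sup\vp_j$ and $\cJ(\vp_j)$, and suppose $\cD(\vp_j)\to\inf_{\cH'}\cD>-\infty$. Then a subsequence converges in $L^1$ to an Einstein potential $u\in\cH'$, and $\cE(\vp_j)\to\cE(u)$.
\end{lemma}
\begin{proof}
Run \eqref{scalar} from $\vp_j$. The variations of $\cL$ and $\cE$ on $[0,1]$ tend to zero. By lemma \ref{smoothing} the flows subconverge smoothly on $(0,1]$. The limit has constant $\cD$, so it is a fixed Einstein potential $u$. Moreover $\cE(u)=\lim\cE(\vp_j)$ and $\cL(u)=\lim\cL(\vp_j)$.

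We may assume $\vp_j\to\vp_\infty$ in $L^1$. Lemma \ref{smoothing} gives $u\geq\vp_\infty$. Since $e^{-\vp_j}$ is bounded in $L^2$, we have $\cL(\vp_\infty)=\cL(u)$. Hence $\vp_\infty=u$ almost everywhere.
\end{proof}

\subsection{Coercivity}
In this subsection we assume that $\cH'$ contains an Einstein potential. Changing the reference form, we take it to be $0$, so that $\MA(0)=\mu$. By Bochner's formula the nonzero eigenvalues of $-\Delta_\omega$ on basic functions are at least $1$. Each $u$ in the finite-dimensional space $\mathcal K=\ker(\Delta_\omega+1)$ is the Hamiltonian of a holomorphic transverse Killing field $\zeta_u$.

\begin{lemma}\label{local}
There is $r_0>0$ such that every Einstein potential $\vp\in\cH'$ with $\cJ(\vp)\leq r_0$ lies in the $G'$-orbit of $0$, up to a constant.
\end{lemma}
\begin{proof}
We first lift $\zeta_u$ to $Y$. For this purpose we add a basic function to $\rho$, so that the connection $\theta=d^c\rho$ has harmonic curvature. The basic form $\iota_{\zeta_u}d\theta$ is then closed, hence exact. So $\zeta_u$ has a lift $\hat\zeta_u$ to $O$ which preserves $\theta$ and commutes with $T_0$. It extends to a holomorphic field on $Y=O\times\fh$. Its product with the complex structure generates a one-parameter subgroup of $G$. This subgroup moves $0\in\cH$ with velocity a fixed nonzero multiple of $u$, up to a constant.

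If $\omega$ and $u$ are $T$-invariant, so is $\hat\zeta_u$. Together with $T$ it generates a compact torus of isometries of $O$ acting holomorphically on $Y$. By maximality $\hat\zeta_u\in\ft$, and the one-parameter subgroup lies in $e^\ft$.

Einstein potentials are stationary for \eqref{scalar}. By lemma \ref{smoothing}, those with $\sup\vp=0$ and $\cJ(\vp)$ small are close to $0$ in $C^\infty$. By the implicit function theorem we can move such a $\vp$ by a small element of $G'$ until it is orthogonal to $\mathcal K$. After adding a small constant, we have $\MA(\vp)=e^{-\vp}\mu$. Then $\|\vp\|_{C^{2,\alpha}}\leq C\|(\Delta_\omega+1)\vp\|_{C^\alpha}\leq C\|\vp\|^2_{C^{2,\alpha}}$, so $\vp=0$.
\end{proof}

\begin{prop}\label{coercive}
Put $\cJ_{G'}(\vp)=\inf_{g\in G'}\cJ(g^*\vp)$. Then $\cD\geq c\,\cJ_{G'}-C$ on $\cH'$. Up to constants, the Einstein potentials in $\cH'$ form one $G'$-orbit.
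\end{prop}
\begin{proof}
For small $u$ we have $\cD(u)\geq\cL(u)-\int u\,d\mu\geq-C\sup|u|^2$. Apply this to the function $u$ of lemma \ref{geodesic}, and let first $\eta$ and then $s$ tend to zero. We get $\cD(\vp)\geq0$. So every Einstein potential minimizes $\cD$, and $\cD$ is $G'$-invariant.

By lemma \ref{local}, both assertions follow if we find $c>0$ such that $\cD\geq c\,\cJ_{G'}$ wherever $\cJ_{G'}\geq r_0$. We follow the scheme of \cite{DR}, using
$$
d(u,\vp)=\sup(\vp-u)-\cE(\vp)+\cE(u)\,.
$$
This function is $G$-invariant and satisfies the triangle inequality, and $d(0,\vp)=\cJ(\vp)$.

If there is no such $c$, we find $\vp_j\in\cH'$ with $\sup\vp_j=0$ and
$$
r_0\leq l_j:=\cJ(\vp_j)\leq\cJ_{G'}(\vp_j)+1/j\,,\qquad\cD(\vp_j)/l_j\to0\,.
$$
Lemma \ref{geodesic} with $s=r_0/l_j$ and $\eta=1/j$ gives $u_j\geq\vp_j-1/j$ such that $\sup u_j\to0$, $\cE(u_j)\to-r_0$ and $\cD(u_j)\to0$. By lemma \ref{compact} and Hartogs' lemma, a subsequence converges to an Einstein potential $u$ with $\cJ(u)=r_0$ and $d(u,u_j)\to0$. By lemma \ref{local}, $u$ lies in the orbit of $0$ up to a constant. Hence
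$$
l_j-1/j\leq\cJ_{G'}(\vp_j)\leq d(u,u_j)+d(u_j,\vp_j)\leq l_j-r_0+o(1)\,,
$$
a contradiction.
\end{proof}

\subsection{Convergence of the flow}

\begin{theorem}\label{conv}
If $\cH$ contains an Einstein potential, then for every solution of \eqref{scalar} the forms $\omega_{\vp_t}$ converge exponentially in $C^\infty$ to a transverse K\"ahler--Einstein form.
\end{theorem}
\begin{proof}
Take the Einstein potential to be $0$. Since $\cD(\vp_t)$ decreases, proposition \ref{coercive} gives $g_t\in G$ with $\cJ(g_t^*\vp_t)\leq C$. By lemma \ref{smoothing} the potentials $g_t^*\vp_{t+s}$, $s\in[\frac12,1]$, are smoothly precompact up to constants. Since $\cD(\vp_t)$ converges, their limits as $t\to\infty$ are Einstein potentials, and these form one orbit. So there are $h_t\in G$ such that $h_t^*\vp_t\to0$ in $C^\infty$, up to constants.

We conclude by a spectral gap argument, as in \cite{PSSW}. The quantities below are $G$-invariant, so we may estimate them after applying $h_t$. Integrals are taken against $\MA(\vp_t)$. Let $\bar f=\int f$ and $y=\int(f-\bar f)^2$. Since $\partial_tf-\Delta f-f$ is constant in space,
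$$
y'=2y-2\int(1+f-\bar f)|\partial f|^2\,.
$$
We have $\int(e^{-f}-1)=0$. The invariance of $\cD$ under the subgroups constructed in lemma \ref{local} gives $\int u_t(e^{-f}-1)=0$ for each $u\in\mathcal K$, with functions $u_t\to u$.

As $f\to0$ uniformly, the component of $f-\bar f$ along $\mathcal K$ is therefore $o(\sqrt y)$. The next eigenvalue of $-\Delta_\omega$ is greater than $1$, so $y'\leq-cy$ for large $t$. By interpolation all the $C^k$ norms of $f$, measured with $\omega_{\vp_t}$, decay exponentially. The equation $\partial_t\omega_{\vp_t}=\ddb f$ gives the result.
\end{proof}

\begin{cor}\label{criterion}
The space $\cH$ contains an Einstein potential if and only if there are $c,C>0$ such that
\begin{equation}\label{Tcoercive}
\cD(\vp)\geq c\inf_{\xi\in\ft}\cJ(\vp_\xi)-C\qquad\text{for all }\vp\in\cH^T\,.
\end{equation}
\end{cor}
\begin{proof}
If there is an Einstein potential, the flow from a $T$-invariant metric produces one in $\cH^T$, and proposition \ref{coercive} applies. A change of reference form alters $\cD$ and $\cJ$ by bounded amounts. Conversely, \eqref{Tcoercive} makes $\cD$ bounded below on $\cH^T$, hence $e^\ft$-invariant. So there is a minimizing sequence with bounded $\cJ$, and lemma \ref{compact} applies.
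\end{proof}

\section{Coercivity and uniform stability}\label{quant}
In this section $\eps>0$ is small and rational. The subspace $\fk$ is rational and so close to $\fh$ that proposition \ref{transfer} and lemma \ref{S} apply, and $m$ is large and divisible. We write $V=V_m(X_\fk)$, $d=\dim V$ and $|s|_0^2=|s|^2e^{-m\psi_\fk}$. The constants $c,C$ do not depend on $\eps,\fk,m$, while $C'$ may depend on them. We use the following result of Blum and Jonsson \cite[Corollary 3.6]{BJ}. For $m$ large, every basis $s_i$ of $V$ and every divisorial valuation $w$ of $X_\fk$ satisfy
\begin{equation}\label{BJ}
\frac1{md}\sum_iw(s_i)\leq(1+\eps)S(w)\,.
\end{equation}

\begin{prop}\label{necessary}
Inequality \eqref{Tcoercive} implies that $\F$ is uniformly K-polystable.
\end{prop}
\begin{proof}
We may assume that \eqref{Tcoercive} holds with $c=\sigma<1$. It forces $b=\chi$, so it gives
\begin{equation}\label{LEN}
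\cL(\vp)\geq(1-\sigma)\cE(\vp)+\sigma\inf\cN_\vp-C\qquad(\vp\in\cH^T)\,.
\end{equation}
Let $v\in\Val$. Letting $\eps\to0$, it is enough to prove
\begin{equation}\label{approx}
A(v)-(1-\sigma)S_\fk(v)-\sigma\tau(v)\geq-C\eps(1+A(v))\,.
\end{equation}
By \eqref{restrict} the left side depends only on $v_{X_\fk}$, and it vanishes if $v_{X_\fk}$ is trivial. So we may assume that $v$ is a nontrivial normalized lift; this does not increase $A=A(v)$.

Let $s_i$ be an eigenbasis of $V$ compatible with $v$, and put
$$
\vp_t=\frac1m\log\sum_ie^{tv(s_i)}|s_i|_0^2\,,\qquad t\geq0\,.
$$
Allowing $C'$ to depend on $v$, we have $|\vp_t|\leq CAt+C'$. For $m$ large the following hold.
\begin{itemize}
\item $\cL(\vp_t)\leq At+C'$. Indeed, let $v_{X_\fk}=q\operatorname{ord}_E$, with $E=\{z=0\}$ near a general point. On $\{|z|^2\leq e^{-qt}\}$ we have $\vp_t\leq C'$, and this set has measure at least $e^{-At}/C'$.
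\item $\inf\cN_{\vp_t}\geq(\tau(v)-\eps)t-C'$. To see this, keep in the sum only the term of weight $m\chi$ with the largest $v(s_i)$.
\item $\lim_{t\to\infty}\cE_\fk(\vp_t)/t\geq S_\fk(v)-\eps$. This slope is the non-Archimedean energy of the test configuration generated by the filtration of $V$, which tends to $S_\fk(v)$ as $m\to\infty$ \cite{BHJ1,BHJ2}.
\end{itemize}
The function $(1-\eps)\vp_t$ lies in $\cH_\fk^T$, and $\cN_{(1-\eps)\vp_t}\geq(1-\eps)\cN_{\vp_t}$ because $\cN_0\geq0$. We subtract its supremum, carry it to $\fh$ by proposition \ref{transfer}, and add the constant back. The resulting elements of $\cH^T$ satisfy the three estimates up to an error $C\eps At+C'$. Inserting them in \eqref{LEN} and letting $t\to\infty$ gives \eqref{approx}.
\end{proof}

For the converse we follow the method of \cite{Zhang}. Two changes are needed, one for the orbifold points and one for the torus.

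\begin{prop}\label{sufficient}
If $\F$ is uniformly K-polystable, then \eqref{Tcoercive} holds.
\end{prop}
\begin{proof}
By lemma \ref{easy} we may take $\sigma$ rational, and $\cD$ is $e^\ft$-invariant. By lemma \ref{growth} it is enough to prove $\cD(\vp)\geq\frac\sigma2\cJ(\vp)-C'$ when $\sup\vp=0$ and $\cN_\vp$ is minimal at $0$. In this case $\cN_\vp\geq\int\vp\,d\mu\geq-C$. Carry $\vp$ to $\fk$ and put $u=(1-\eps^2)(\vp'-\eps)$. Then
\begin{equation}\label{u}
u\leq(1-2\eps)\vp\leq0\,,\qquad\cE_\fk(u)\geq-(1+C\eps)\cJ(\vp)-C\,.
\end{equation}
For a bounded function $w$ on $X_\fk$ put $\|s\|_w^2=\int|s|_0^2e^{-(m+1)w}d\mu$. Choose an eigenbasis $s_i$ of $V$, with weights $p_i$, which is orthonormal for $\|\cdot\|_0$ and orthogonal for $\|\cdot\|_u$. Write $\|s_i\|_u^2=e^{-(m+1)\lambda_i}$.

\medskip
\noindent$\bullet$ {\em There is a probability vector $a'$ with $a'_i\leq(1+\eps)/d$ and $\sum a_i'\lambda_i\geq(1+\eps)\cE_\fk(u)$.}
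Let $u_t$ be the weak geodesic from $0$ to $u$, and let $\dot u\leq0$ be its initial velocity. From $t\cE_\fk(u)=\cE_\fk(u_t)\leq\int u_t\MA_\fk(0)$ we get $\cE_\fk(u)\leq\int\dot u\,\MA_\fk(0)$.

The norm $\|\cdot\|_{u_t}$ is the $L^2$ norm of $n$-forms with values in the $(m+1)$-st power of the orbifold anticanonical bundle. We apply the positivity of direct images \cite{Bo,PT} on a log resolution. It says that the logarithm of the dual norm of a holomorphic $V^*$-valued function is subharmonic on the strip $0<t=\mathrm{Re}\,z<1$. Let $H_t$ be the Gram matrix of $\|\cdot\|_{u_t}$ and $\Lambda=(m+1)\mathrm{diag}(\lambda_i)$. The maximum principle for the functions $e^{-z\Lambda/2}\ell$, $\ell\in V^*$, gives $H_t\geq e^{-t\Lambda}$. Differentiating at $t=0$, we find
\begin{equation}\label{toeplitz}
\sum_i\lambda_i|\langle s,s_i\rangle_0|^2\geq\int\dot u\,|s|_0^2\,d\mu\qquad(s\in V)\,.
\end{equation}

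For a subspace $V'\subset V$ let $B_{V'}=\sup\{|s|_0^2:s\in V',\ \|s\|_0=1\}$ be its Bergman density. Off the orbifold locus, the local mean value inequality gives the standard bound $B_V\mu\leq(1+o(1))\,d\,\MA_\fk(0)$, locally uniformly as $m\to\infty$. This fails at the orbifold points, so we discard some sections.

Let $U$ be a neighbourhood of the orbifold locus. For $m$ large, the mean value inequality in the charts gives $B_V\leq C_\fk d$ everywhere, and $|s|_0^2\leq C_\fk d\int_U|s|_0^2d\mu$ on a smaller neighbourhood. Here $C_\fk$ depends only on $\fk$. Fix $\kappa>0$ with $C_\fk\kappa\mu\leq\MA_\fk(0)$. Let $V'$ be spanned by the eigenvectors of the form $\int_U|s|_0^2d\mu$ with eigenvalue at most $\kappa$. Its codimension is at most $C_\fk d\,\mu(U)/\kappa$. Taking first $U$ small and then $m$ large, we obtain
$$
d':=\dim V'\geq d/(1+\eps)\,,\qquad B_{V'}\mu\leq(1+\eps)\,d'\,\MA_\fk(0)\,.
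$$
Let $d'a_i'$ be the squared norm of the projection of $s_i$ to $V'$. Summing \eqref{toeplitz} over an orthonormal basis of $V'$ gives the claim.

\medskip
\noindent$\bullet$ {\em There is a probability vector $a''$ with $\sum a''_ip_i=m\chi$ and $\sum a_i''\lambda_i\geq-C'$.}
Define $\lambda(w)$ by $e^{-(m+1)\lambda(w)}=\min\|s\|^2_w/\|s\|_0^2$. It is increasing in $w$. For $m$ large we have
$$
\lambda((1-\eps^2)w)\geq(1-\eps^2)\sup w-C'\qquad\text{for all }w\in\cH_\fk\,.
$$
Indeed, there is a point $x$ in a fixed coordinate ball with $w(x)\geq\sup w-C'$. The weight has curvature at least $(m+1)\eps^2\omega_\fk$. So the Ohsawa--Takegoshi and H\"ormander estimates give, as in \cite{Dem}, a section with $|s|_0(x)=1$ and squared norm at most $C'e^{-(m+1)(1-\eps^2)w(x)}$.

A change of variables gives $\|s_i\|^2_{u_\xi}=e^{-\langle p_i-m\chi,\xi\rangle}\|s_i\|_u^2$. Moreover $u_\xi\geq(1-\eps^2)(\vp'_\xi-\eps)-C\eps^2|\xi|$ and $\sup\vp'_\xi\geq\cN_{\vp'}(\xi)$. By proposition \ref{transfer} iii, for $\xi\in\fa$ and $\eps$ small,
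$$
\max_i\Big(\lambda_i+\frac{\langle p_i-m\chi,\xi\rangle}{m+1}\Big)=\lambda(u_\xi)\geq(c\eps-C\eps^2)|\xi|-C'\geq-C'\,.
$$
Since $p_i-m\chi\in\fk^\perp$, the left side is at least $-C'$ for all $\xi\in\ft$. The claim follows by linear programming duality.

\medskip
\noindent$\bullet$ {\em Put $a=(1-\sigma)a'+\sigma a''$ and $\gamma=(1+\eps)^{-4}$. Then $\int\prod_i|s_i|_0^{-2\gamma a_i/(m+1)}d\mu\leq C'$.}
The pairs of probability vectors with $a_i'\leq(1+\eps)/d$ and $\sum a_i''p_i=m\chi$ form a rational polytope. By H\"older's inequality we may assume that $(a',a'')$ is a vertex. Then $\prod s_i^{la''_i}\in R_{lm\chi}$ for some integer $l$.

Let $v$ be the normalized lift of an invariant divisor over $X_\fk$. By \eqref{BJ}, lemma \ref{S} and \eqref{uniform},
$$
\frac1m\sum_ia_iv(s_i)\leq(1+\eps)^3(1-\sigma)S(v)+\sigma\tau(v)\leq(1+\eps)^3A(v)\,.
$$
So the integral is finite. The orthonormal eigenbases form a compact set. Hence the bound is uniform, by the semicontinuity theorem of Demailly and Koll\'ar \cite{DK} applied in the orbifold charts.

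\medskip
Now put $F=\frac1{m+1}\log\sum e^{(m+1)\lambda_i}|s_i|_0^2$. Then
$$
F\geq\sum_ia_i\Big(\lambda_i+\frac{\log|s_i|_0^2}{m+1}\Big)\,,\qquad\int e^{(m+1)(F-u)}d\mu=d\,.
$$
Define $\gamma'$ by $1/\gamma'=1/\gamma+1/(m+1)$; we may assume $\gamma'\geq1-C\eps$. H\"older's inequality, the three claims and \eqref{u} give
$$
\log\int e^{-\gamma'(1-2\eps)\vp}d\mu\leq\log\int e^{-\gamma'u}d\mu\leq(1-\sigma+C\eps)\cJ(\vp)+C'\,.
$$
Interpolating with the case $p=2$ of lemma \ref{MT}, we get $-\cL(\vp)\leq(1-\sigma+C\eps)\cJ(\vp)+C'$. Since $C$ does not depend on $\eps$, we can fix $\eps$ with $C\eps\leq\sigma/2$, then $\fk$, and then $m$. This gives $\cD(\vp)\geq\frac\sigma2\cJ(\vp)-C'$.
\end{proof}

\section{Proof of theorem \ref{main}}\label{final}
It remains to show that K-polystability is automatically uniform. Recall that the stability threshold $\delta$ of a log Fano pair is the infimum of $A(E)/S(E)$ over all divisors $E$ over it. We need the following two results.

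\begin{theorem}[\cite{LXZ,BHLLX}; see the postscript in \cite{Zhuang}]\label{LXZ}
If a log Fano pair has $\delta<1$, then $\delta$ is computed by a prime divisor which is invariant under all automorphisms of the pair.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.5]{XZ}}]\label{XZ}
On a log Fano pair, the orders of the local fundamental groups of the smooth locus are bounded in terms of the dimension and of lower bounds for $\delta$ and for the anticanonical volume.
\end{theorem}

In particular, such a bound holds for the Cartier index of every $\Q$-Cartier Weil divisor.

\subsection{A boundedness result}
We write $R^{(N)}=\bigoplus_lV_{lN}(W)$.

\begin{prop}\label{bounded}
Suppose that $b=\chi$ and that $\F$ is not uniformly K-polystable. Then there is $N$ with the following property. For every small rational $\sigma>0$ there is $v\in\Val$ such that $\gr_vR^{(N)}$ is generated in degree one and
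\begin{equation}\label{violate}
A(v)<(1-\sigma)S(v)+\sigma\tau(v)\,.
\end{equation}
\end{prop}
\begin{proof}
All the constants called $C$, $\delta_0$, $\alpha$ below are independent of $\sigma$ and $\fk$.

\medskip
\noindent$\bullet$ {\em The choice of $v$.}
By assumption there are $v_0\in\Val$ and a divisor $\Gamma=\frac1l\dv f_0$, with $f_0\in R_{l\chi}$, such that $A(v_0)-\sigma v_0(\Gamma)<(1-\sigma)S(v_0)$. For rational $\fk$ we consider the pair $(X_\fk,\Delta_\fk+\sigma\Gamma)$. If $w$ is a normalized lift, the log discrepancy and the $S$-invariant of $w_{X_\fk}$ for this pair are
$$
A(w)-\sigma w(\Gamma)\geq A(w)/2\,,\qquad(1-\sigma)S_\fk(w)\leq CA(w)\,,
$$
by \eqref{izumi} and because $\sigma$ is small. So the pair is log Fano. Let $\delta_\fk$ be its threshold.

Testing with the restriction of $v_0$, and using \eqref{restrict} and lemma \ref{S}, we see that $\delta_\fk$ stays below some number less than $1$ as $\fk\to\fh$. By theorem \ref{LXZ} there is a normalized lift $v$ with
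$$
A(v)-\sigma v(\Gamma)=\delta_\fk(1-\sigma)S_\fk(v)\,.
$$
In particular $\delta_\fk\geq\delta_0>0$. By lemma \ref{S} we can fix $\fk$ such that $\delta_\fk S_\fk(v)<S(v)$. Then \eqref{violate} holds, and $v$ is not toric since $b=\chi$. Thus $v_W$ is a multiple of $\operatorname{ord}_E$ for an invariant prime divisor $E$ over $W$.

\medskip
\noindent$\bullet$ {\em There is $\alpha>0$ with the following property. For every nonconstant eigenfunction $f\in R$ and every $\eta>0$ there is an effective divisor $B\sim_\Q-(K_W+\Delta_W)$ such that $(W,\Delta_W+B)$ is log canonical and}
\begin{equation}\label{complement}
B\geq\frac\alpha{\deg f}\dv f\,,\qquad A_{W,\Delta_W+B}(E)<\eta\,.
\end{equation}
We use basis type divisors as in \cite{LXZ}, and move them from $X_\fk$ to $W$. Since $\chi$ is interior to $\cC$, there is $0\neq g\in R_{l\chi}$ divisible by $f^j$, with $l\leq Cj\deg f$. Choose an eigenbasis $s_i$ of $V_m(X_\fk)$ compatible both with $v$ and with the filtration by powers of $g$. Put $B_m=\frac1{md_m}\sum\dv s_i$. As $m\to\infty$ we have $v(B_m)\to S_\fk(v)$ and
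$$
B_m\geq\frac1{md_m}\sum_{e\geq1}d_{m-el}\,\dv g=\frac{1+o(1)}{l(n+1)}\dv g\,.
$$
Let $B'=\sigma\Gamma+(1-\sigma)\delta_\fk(1+\eps)^{-1}B_m$, with $\eps$ small and $m$ large. By \eqref{BJ} the pair $(X_\fk,\Delta_\fk+B')$ is log canonical. Moreover $A(v)-v(B')$ is as small as we wish.

Now regard $B'$ as a divisor on $Z$. Since $\sigma+(1-\sigma)\delta_\fk\leq1$ and $a\geq0$, formula \eqref{restrict} for $X_\fk$ gives $A(w)\geq w(B')$ for all $w\in\Val$. Formula \eqref{restrict} for $W$ reads
$$
A(w)-w(B')=A_{W,\Delta_W+B'}(w_W)+(1-\deg B')\,a\,.
$$
Taking $w=\wt_{\deg}$ we get $\deg B'\leq1$. Taking normalized lifts we see that $(W,\Delta_W+B')$ is log canonical. Taking $w=v$ we see that the log discrepancy of $E$ is small. It remains to add to $B'$ a general divisor in the class $-(1-\deg B')(K_W+\Delta_W)$.

\medskip
\noindent$\bullet$ {\em The divisor $E$ degenerates $W$ to a log Fano pair with $\alpha$-invariant at least $\alpha$.}
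By \eqref{complement}, $E$ has log discrepancy less than $1$ for a log Fano pair on $W$. By \cite{BCHM} it appears on a model of Fano type, so its filtration is finitely generated. It defines a normal test configuration $(\cW,\Delta_\cW)$ with integral central fibre $W_0$. Since $W_0$ is irreducible and principal, $K_\cW+\Delta_\cW$ and the closures of the divisors $B$ and $\dv f$ are $\Q$-Cartier.

For $B$ as in \eqref{complement}, with closure $\mathcal B$, the pair $(\cW,\Delta_\cW+\mathcal B+(1-A_{W,\Delta_W+B}(E))W_0)$ is crepant birational to $(W\times\mathbb A^1,(\Delta_W+B)\times\mathbb A^1+W\times0)$. So it is log canonical. Let $D_f$ be the closure of $\dv f/\deg f$. Letting $\eta\to0$, we find that
$$
(\cW,\Delta_\cW+\alpha D_f+W_0)\quad\text{is log canonical for every }f\,.
$$
The restriction of $D_f$ to $W_0$ is defined by the initial term of $f$. Every eigenvector of $\T\times\C^*$ in the graded ring is such an initial term.

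A log canonical centre of $(\cW,\Delta_\cW+W_0)$ properly contained in $W_0$ would be invariant under $\T\times\C^*$. It would then lie in some $D_f$, which is impossible. So this pair is plt, and $(W_0,\Delta_0)$ is log Fano, where $\Delta_0$ is the restriction of $\Delta_\cW$. By adjunction, every invariant effective divisor in the class $-(K_{W_0}+\Delta_0)$ has log canonical threshold at least $\alpha$. The same holds for the other divisors in this class, because they degenerate under the torus to invariant ones.

\medskip
\noindent$\bullet$ {\em The bound for $N$.}
We have $\delta(W_0,\Delta_0)\geq\alpha$ by \cite{BJ}. The volume of $(W_0,\Delta_0)$ is that of $(W,\Delta_W)$, and a fixed multiple of $\Delta_0$ is integral. By theorem \ref{XZ}, a fixed multiple of $K_{W_0}+\Delta_0$ is Cartier. Effective base point freeness \cite{Kollar}, Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity then give $N$, independent of $\sigma$, such that the section ring of $-N(K_{W_0}+\Delta_0)$ is generated in degree one.

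The sheaf $\mathcal O(-N(K_\cW+\Delta_\cW))$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}, so it restricts to this line bundle and is invertible near $W_0$. By vanishing, the sections of its powers extend from $W_0$ to $\cW$. Hence the section ring is $\gr_vR^{(N)}$.
\end{proof}

\subsection{From polystability to uniform polystability}

\begin{prop}\label{poly}
If $\F$ is K-polystable, then it is uniformly K-polystable.
\end{prop}
\begin{proof}
Suppose not. By lemma \ref{easy} we have $b=\chi$. Take $\sigma_j\to0$, and let $v_j$ and $N$ be given by proposition \ref{bounded}. Choose eigenbases $x_{j1},\dots,x_{jq}$ of $V_N(W)$ compatible with $v_j$, whose weights $p_1,\dots,p_q$ do not depend on $j$. Put $w_j=(v_j(x_{ji}))_i\in\Q^q_{\geq0}$.

Each basis embeds $W$ and the components of $\Delta_W$ in $\mathbb P^{q-1}$. The Hilbert functions of the resulting ideals do not depend on $j$. Only finitely many monomial ideals have a given Hilbert function \cite{Mac}. So all the reduced Gr\"obner bases of all these ideals have degree at most some $N_1$.

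Subdivide the orthant $\R^q_{\geq0}$ by the hyperplanes on which two monomials of the same degree $\leq N_1$ have equal weight. Passing to a subsequence, all the $w_j$ lie in one relatively open cone $\Pi$. Fix a term order which selects monomials of lowest $w_1$-weight. Passing to a further subsequence, the initial monomial ideals of $W$ and of the components of $\Delta_W$ do not depend on $j$.

For rational $w\in\bar\Pi$ let $v_{j,w}$ be the filtration of $R^{(N)}$ generated by giving $x_{ji}$ the weight equal to the $i$-th entry of $w$. Generation in degree one means that $v_{j,w_j}=v_j$. By Gr\"obner theory \cite[Chapters 1 and 2]{Sturmfels}, the standard monomials form a basis compatible with $v_{j,w}$. Moreover the initial ideal of $W$ for $w$ degenerates to the one for $w_j$. The latter is prime, hence so is the former.

Thus $v_{j,w}$ is a valuation with finitely generated graded ring, and it is divisorial or trivial by a count of dimensions. It extends uniquely to an element of $\Val$, by taking powers of eigenfunctions. This extension is finitely generated, because $\gr R$ is a domain with a finitely generated Veronese subring.

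We claim that $\beta(v_{j,w})=\ell(w)$ for a linear function $\ell$ independent of $j$. First, $S_\fk(v_{j,w})$ is a limit of averages of the $w$-weights of standard monomials, by the remark on sublattices in the proof of lemma \ref{S}. So $S(v_{j,w})$ has the required form. The same is true of the analogous average $S_W$ over the spaces $V_m(W)$.

Next, by \eqref{restrict} and \cite[Theorem 5.2 and Section 6]{Fujita}, $A(v_{j,w})-S_W(v_{j,w})$ is the normalized Donaldson--Futaki invariant of the test configuration of $(W,\Delta_W)$ defined by $w$. This invariant is a fixed linear combination of the coefficients of the weight polynomials of $W$ and of the components of $\Delta_W$. These are again sums of $w$-weights of standard monomials. The claim follows.

Let $e_1,\dots,e_k$ be rational generators of $\bar\Pi$. By K-polystability $\ell(e_a)\geq0$, and if $\ell(e_a)=0$, then $e_a$ has the form $(\langle p_i,\xi\rangle)_i$. Hence we can write
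$$
w_j=(\langle p_i,\xi_j\rangle)_i+w_j'\,,\qquad w'_j\geq0\,,\qquad|w_j'|\leq C\ell(w_j)=C\beta(v_j)\,.
$$
For $0\neq f\in R_p\subset R^{(N)}$ this gives $0\leq v_j(f)-\langle p,\xi_j\rangle\leq C\beta(v_j)\deg p$. Since $b=\chi$, it follows that $\tau(v_j)-S(v_j)\leq C\beta(v_j)$. Now \eqref{violate} gives
$$
0\leq\beta(v_j)<\sigma_j\big(\tau(v_j)-S(v_j)\big)\leq C\sigma_j\,\beta(v_j)\,,
$$
which is impossible for large $j$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Conditions (3) and (4) are equivalent by lemma \ref{easy} and proposition \ref{poly}. By corollary \ref{criterion} and propositions \ref{necessary} and \ref{sufficient}, they hold if and only if $\cH$ contains an Einstein potential. Condition (1) gives such a potential, by lifting to $\tilde M$. Clearly (2) implies (1).

Suppose finally that $\cH$ contains an Einstein potential, and let $\omega_0\in2\pi c_1^B$ be a transverse K\"ahler form on $M$. By the basic $\partial\bar\partial$-lemma \cite{EKA} it is the Ricci form of a transverse volume form. So its lift equals $\omega_\vp$ for some $\vp\in\cH$. By theorem \ref{conv} the flow from this lift converges exponentially. By uniqueness it is invariant under the deck transformations of $\tilde M$. So the flow and its limit descend to $M$, which proves (2).
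\end{proof}

\subsection{The Sasaki and toric cases}
Let $M$ be a Sasaki manifold with $c_1^B$ a positive multiple of $[d\eta]$. The K\"ahler cone over its universal cover is a cone model, with $\fh$ spanned by the Reeb field. Theorem \ref{main} then gives a valuative form of the theorem of \cite{CS}, together with the convergence of the Sasaki--Ricci flow. It also covers irregular Sasaki manifolds for which $c_1^B$ is positive but not proportional to $[d\eta]$.

If $\dim T=n+r$, every $v\in\Val$ is toric. K-polystability then says that $\chi$ is the barycentre of the polytope $P=\cC\cap(\chi+\fh^\perp)$, in agreement with \cite{BB}. For example, let $Z=\C^5$ and $\chi=(1,\dots,1)$, and let $\fh$ be spanned by $(1,\dots,1)$, $(\cos\frac{2\pi j}5)_j$ and $(\sin\frac{2\pi j}5)_j$. Then $P$ is a regular pentagon. So the $\fh$-orbits foliate the $7$-manifold $\{z:(|z_j|^2)_j\in P\}$ with a transverse K\"ahler--Einstein metric, and \eqref{KRF} converges from every initial metric. The regular pentagon is not projectively equivalent to a rational polygon, so this transverse geometry does not come from a toric Sasaki manifold.

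\end{document}
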